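\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}

\title[The ergodic theorem for word spheres]{The pointwise ergodic theorem for word spheres in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
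Fix any finite generating set of an acylindrically hyperbolic group. We prove that, in every probability measure preserving action, the spherical averages of an $L\log L$ function converge almost everywhere along the residue classes of a fixed modulus. They converge to the space mean as soon as one finite index subgroup, independent of the action, is ergodic. This covers all word metrics on mapping class groups and on $\mathrm{Out}(F_n)$. The proof replaces the Bowen-Series coding by a renewal coding of shortest words, which needs neither planarity nor hyperbolicity of the Cayley graph. For geometric presentations of surface groups we identify the limit in every action.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group generated by a finite set $\cX=\cX^{-1}$. We write $|g|$ for the word length, $d$ for the left invariant word metric, and $S_n$, $B_n$ for the sphere and the ball of radius $n$ about the identity. The \emph{growth function} is $\sigma_n=\#S_n$ and the \emph{volume entropy} is
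\[ \log\lambda=\lim_{n\to\infty}\frac1n\log\sigma_n . \]

Suppose for a moment that $G$ is the fundamental group of a closed surface of negative Euler characteristic, and that $\cX$ comes from a \emph{geometric} presentation, one whose Cayley 2-complex is a plane. Shortest words can then be read as itineraries of a circle map, by a construction of Bowen and Series \cite{BS} extended by Los \cite{Lo}. Alsed\`a, Juher, Los and Ma\~nosas \cite{AJLM} compared itineraries with spheres for a whole family of such maps, and obtained $1/\lambda$ as the first zero of a kneading determinant.

The entropy records only the size of the spheres. A finer question, and one of the main uses of these codings, is how the spheres are distributed when the group acts. Let $G$ act on a probability space $(\Omega,\mu)$ preserving the measure, put $\pi(g)f=f\circ g^{-1}$, and consider the \emph{spherical averages}
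\[ A_nf=\frac1{\sigma_n}\sum_{g\in S_n}\pi(g)f . \]
The problem is whether they obey an analogue of Birkhoff's theorem; see the survey \cite{Nev}. The closest earlier results are these.
\begin{itemize}
\item For a free group with a free basis, $A_{2n}f$ converges almost everywhere for $f\in L^q$ with $q>1$ \cite{NS}, and for $f\in L\log L$ \cite{Bu}. This fails in $L^1$ \cite{Ta}.
\item Bufetov, Klimenko and Series \cite{BKS} proved the same convergence for Fuchsian groups generated by the side pairings of a suitable domain with even corners. They use a reversible variant of the Bowen-Series coding, and ask for such a coding in more general hyperbolic groups.
\item For word hyperbolic groups, the Ces\`aro means of $A_nf$ converge \cite{BKK,PS,BN} and $A_n$ satisfies maximal inequalities \cite{BN}. Under exponential mixing assumptions on the action, $A_nf$ itself converges \cite{FN}.
\end{itemize}

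Here we treat all \emph{acylindrically hyperbolic} groups \cite{Os}. This class contains the non-elementary hyperbolic and relatively hyperbolic groups, the mapping class groups of closed surfaces of genus at least two, and $\mathrm{Out}(F_n)$ for $n\ge2$. The usual tools are not available for their word metrics. For mapping class groups, for example, it is open whether some word metric has a geodesic automatic structure, or even one strongly contracting element; see \cite{DY1}.

For a subgroup $H$, let $E_H$ be the conditional expectation onto the $H$-invariant sets.

\begin{MainTheorem}\label{A}
Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set $\cX$. There are an integer $p\ge1$, a normal subgroup $N$ of finite index and probability measures $\tau_0,\dots,\tau_{p-1}$ on $G/N$ such that every probability measure preserving action of $G$ has the following properties.
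\begin{enumerate}
\item[(a)] The operator $f\mapsto\sup_n|A_nf|$ is bounded on $L^q$ for each $q>1$, and from $L\log L$ to $L^1$.
\item[(b)] For $f\in L\log L$ and $0\le r<p$,
\[ \lim_{n\to\infty}A_{pn+r}f=\sum_{\gamma\in G/N}\tau_r(\gamma)\,\pi(\gamma)E_Nf \]
almost everywhere and in $L^1$. In particular, if $N$ acts ergodically, then the averages of $f$ over $S_n$ and over $B_n$ converge almost everywhere to $\int f\,d\mu$.
\item[(c)] If $N$ has no almost invariant vectors among the $L^2$ functions of mean zero, then there are $C>0$ and $\theta<1$ with $\|A_nf-\int f\,d\mu\|_2\le C\theta^n\|f\|_2$ for all $n$ and all $f\in L^2$.
\end{enumerate}
\end{MainTheorem}

The ergodicity of $N$ is automatic for weakly mixing actions. In general neither the modulus $p$ nor the weights $\tau_r$ can be removed, as the examples in Section~\ref{geometric} show. For the presentations of \cite{AJLM} we can determine them. As in that paper, all relations are assumed to have length at least three. Let $G^+$ be the subgroup of elements represented by words of even length.

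\begin{MainTheorem}\label{B}
Let $\cX$ come from a geometric presentation of the fundamental group of a closed surface of negative Euler characteristic. Then $\sigma_n\lambda^{-n}$ has a positive limit. In every probability measure preserving action and for every $f\in L\log L$, we have $A_{2n}f\to E_{G^+}f$ almost everywhere and in $L^1$. If some relation has odd length, then $A_nf\to E_Gf$ in the same sense.
\end{MainTheorem}

When all relations have even length and the surface is orientable, the convergence is covered by \cite{BKS}.

\begin{remark}
In \cite{AJLM}, planarity confines the geodesics between two vertices to a gallery of width two. We recover a weak form of this picture. Outside an exponentially small set, a shortest word has \emph{cuts}, places which every competing geodesic must pass at bounded distance. Only finitely much information crosses a cut, so the spheres are described by finitely many renewal processes. The main work is to show that these processes generate subgroups of finite index, and that their averages converge without Ces\`aro summation. No reversibility is needed. We do not obtain explicit bounds for $p$ or $[G:N]$.
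\end{remark}

Several ideas are borrowed. The passage from martingales to maximal inequalities follows \cite{Bu}, and the sets we average over are relatives of those in \cite{BN}. The counting in Section~\ref{cylinders} is in the spirit of Fujiwara and Sela \cite{FS}. Genericity estimates like those of Section~\ref{progress} are due to Choi \cite{Ch} and, in exponential form, to Ding and Yang \cite{DY2}. Lemma~\ref{meeting} is a form of Sisto's geometric separation \cite{Si}. The cuts imitate the cone points of Ornstein-Zernike theory \cite{CIV}, and their states are modelled on Cannon's cone types \cite{Ca}. The use of loop semigroups, and the finite index property in the presence of a finite automaton, come from \cite{GMM,GTT}. The counting estimates are only tools here, but we prove all those needed for Theorem~\ref{A}.

Section~\ref{review} fixes an action on a quasi-tree. Section~\ref{cylinders} proves the maximal inequality, and Section~\ref{progress} shows that typical elements advance linearly in the quasi-tree. Cuts are studied in Section~\ref{cuts} and give the renewal coding in Section~\ref{renewalsec}. The subgroup $N$ is constructed in Section~\ref{loops}. Theorem~\ref{A} is proved in Section~\ref{proofA}, and Section~\ref{geometric} contains Theorem~\ref{B} and the examples.

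\section{Review of acylindrical actions on quasi-trees}\label{review}

An isometric action on a space with metric $\rho$ is \emph{acylindrical} if for each $r$ there are $D(r)$ and $K(r)$ such that, for all points $x,y,x',y'$ with $\rho(x,y)\ge D(r)$,
\begin{equation}\label{acyl}
\#\{g:\rho(gx,x')\le r,\ \rho(gy,y')\le r\}\le K(r).
\end{equation}
The usual definition has $x'=x$ and $y'=y$, and is equivalent after doubling $r$. A group is acylindrically hyperbolic if it has a non-elementary acylindrical action on a Gromov hyperbolic space. Such an action has infinitely many pairwise independent loxodromic elements \cite{Os}.

\begin{theorem}[Balasubramanya \cite{Ba}]
An acylindrically hyperbolic group has a generating set, possibly infinite, whose Cayley graph $Y$ is quasi-isometric to a tree and carries a non-elementary acylindrical action of the group.
\end{theorem}

Adding $\cX$ to this generating set is a bi-Lipschitz change. So we assume that the metric $\rho$ of $Y$ satisfies $\rho\le d$. Put $\rho(g)=\rho(1,g)$. We say \emph{word path} and \emph{word geodesic} when referring to $\cX$. The letters $c,C$ denote positive constants that may change from line to line.

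As a quasi-tree, $Y$ has the bottleneck property \cite{Ma}: there is $\Delta$ such that every path from $x$ to $y$ passes within $\Delta$ of each vertex of any geodesic $[x,y]$. Define
\[ x\wedge y=\max\{i:\ x\text{ and }y\text{ are joined by a path in }Y\text{ whose vertices all have }\rho\ge i\}. \]
This is $1$-Lipschitz in each variable, and $x\wedge x=\rho(x)$. We will use constantly, and without comment, that
\[ x\wedge z\ge\min(x\wedge y,\ y\wedge z). \]

Let $(x\cdot y)=\frac12(\rho(x)+\rho(y)-\rho(x,y))$. The distance from $1$ to $[x,y]$ is at least $(x\cdot y)$, and exceeds it by a bounded amount. The bottleneck property therefore gives $\delta$ with
\begin{equation}\label{gromov}
(x\cdot y)\le x\wedge y\le(x\cdot y)+\delta .
\end{equation}
Together with the identity $(a\cdot ab)+(a^{-1}\cdot b)=\rho(a)$, this yields
\begin{equation}\label{product}
\rho(ab)\ge\rho(a)+\rho(b)-2(a^{-1}\wedge b),\qquad a\wedge ab\ge\rho(a)-(a^{-1}\wedge b).
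\end{equation}

\begin{definition}
Let $\rho(u)>2\kappa$. An element $a$ is a $(u,\kappa)$-marker of $g$ if, writing $g=aub$, we have $a^{-1}\wedge u\le\kappa$ and $u^{-1}\wedge b\le\kappa$.
\end{definition}

In this situation $u\wedge ub>\kappa$ by \eqref{product}, so $a^{-1}\wedge ub\le\kappa$. Symmetrically $(au)^{-1}\wedge b\le\kappa$. Hence
\begin{equation}\label{marker}
a\wedge g\ge\rho(a)-\kappa,\qquad au\wedge g\ge\rho(au)-\kappa .
\end{equation}

\begin{lemma}\label{markers}
For each $\kappa$ there are $D_\kappa>2\kappa$ and $K_\kappa$ such that, if $\rho(u)\ge D_\kappa$, the $(u,\kappa)$-markers satisfy:
\begin{enumerate}
\item[(a)] Each $g$ has at most $K_\kappa$ markers $a$ with a given value of $\rho(a)$.
\item[(b)] If $a$ is a marker of $g$ and $g\wedge g'>\rho(au)+\kappa$, then $a$ is a marker of $g'$.
\item[(c)] If $a$ is a marker of $g$ and $\rho(a)>\rho(h)+\kappa$, then $ha$ is a marker of $hg$.
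\end{enumerate}
\end{lemma}

\begin{proof}
Let $a,a'$ be markers of $g$ with $\rho(a)=\rho(a')=i$. By \eqref{product} and \eqref{marker}, $a\wedge a'\ge i-\kappa$ and $au\wedge a'u\ge i+\rho(u)-3\kappa$. By \eqref{gromov}, both $\rho(a,a')$ and $\rho(au,a'u)$ are at most $6\kappa+2\delta$. So (a) follows from \eqref{acyl}.

For (b), write $g=aub$ and $g'=aub'$. Translating by $(au)^{-1}$ a path that realizes $g\wedge g'$, we get $b\wedge b'>\kappa$. Thus $u^{-1}\wedge b'\le\kappa$. For (c), we have $a^{-1}\wedge a^{-1}h^{-1}\ge\rho(a)-\rho(h)>\kappa$. Thus $(ha)^{-1}\wedge u\le\kappa$.
\end{proof}

High powers of four independent loxodromic elements give a constant $\kappa_0$ and a set $F$ of four \emph{connectors} such that, for distinct $u,u'\in F$,
\[ u\wedge u'\le\kappa_0,\qquad u^{-1}\wedge u'^{-1}\le\kappa_0,\qquad\rho(u)>\max(D_{\kappa_0},4\kappa_0+\delta). \]
Let $\ell=\max_{u\in F}|u|$. We say that $u\in F$ \emph{connects $a$ to $b$} if $a$ is a $(u,\kappa_0)$-marker of $aub$. A given $a$ rules out at most one connector, and so does a given $b$. Hence for any $a,b,b'$ some $u\in F$ connects $a$ to both $b$ and $b'$.

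\section{Cylinder sets and the maximal inequality}\label{cylinders}

Let $\cD_i$ be the partition of $G$ in which distinct $x,y$ share a class if $x\wedge y\ge i$. Then $\cD_0$ is trivial and $\cD_{i+1}$ refines $\cD_i$. The \emph{cylinder set}
\[ \cC_z=\{g:g\wedge z\ge\rho(z)-\kappa_0\} \]
is a class of one of these partitions, so two cylinder sets are nested or disjoint. By \eqref{marker}, $zub\in\cC_z$ whenever $u$ connects $z$ to $b$.

\begin{lemma}\label{antichain}
For each $n$ there is $Z\subset B_{n+3\ell}$ with $\#Z\ge c\,\#B_n$ such that the sets $\cC_z$, $z\in Z$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $Z$ contain one $z$ for each minimal member of $\{\cC_z:z\in B_{n+3\ell}\}$. A \emph{fork} is a pair $(j,P)$, where $P$ is a class of $\cD_j$ and $P\cap Z$ meets at least two classes of $\cD_{j+1}$. Each fork increases the number of classes that meet $Z$, so there are fewer than $\#Z$ forks.

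Given $a\in B_n$, choose $u_1,u_2\in F$ such that $u_1$ connects $a$ to $u_2$, and put $y=au_1u_2$. Choose distinct $u,u'\in F$ with $y^{-1}\wedge u\le\kappa_0$ and $y^{-1}\wedge u'\le\kappa_0$. By \eqref{gromov} and \eqref{product}, the number $j=yu\wedge yu'$ satisfies
\[ \rho(y)-\kappa_0\le j\le\rho(y)+\kappa_0+\delta<\min(\rho(yu),\rho(yu'))-\kappa_0 . \]
So $\cC_{yu}$ and $\cC_{yu'}$ lie in the same class $P$ of $\cD_j$ and in different classes of $\cD_{j+1}$. Both meet $Z$, so $(j,P)$ is a fork.

Every $g\in P$ has $g\wedge y\ge\rho(y)-\kappa_0>\rho(au_1)+\kappa_0$. By Lemma~\ref{markers}(b), $a$ is a $(u_1,\kappa_0)$-marker of $g$. Since $|\rho(a)-j|$ is bounded, Lemma~\ref{markers}(a) shows that each fork arises from boundedly many $a$.
\end{proof}

\begin{lemma}\label{growth}
We have $\lambda^n\le\sigma_n\le\#B_n\le C\lambda^n$, and $\lambda>1$.
\end{lemma}

\begin{proof}
The group contains a free subgroup of rank two, so $\lambda>1$. The first inequality holds because $\sigma_n$ is submultiplicative. For $z$ in the set $Z$ above, $\cC_z$ contains at least $\#B_m/4$ elements $zub$ with $u\in F$ and $b\in B_m$. Hence
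\[ \#B_{4\ell}\,\#B_{n+m}\ge\#B_{n+m+4\ell}\ge c\,\#B_n\,\#B_m . \]
So a constant multiple of $\#B_n$ is supermultiplicative, and Fekete's lemma gives the last inequality.
\end{proof}

Define $Mf=\sup_m\lambda^{-m}\sum_{g\in B_m}\pi(g)|f|$.

\begin{proposition}\label{maximal}
We have $\|Mf\|_q\le C\frac q{q-1}\|f\|_q$ for $1<q<\infty$, and $\|Mf\|_1\le C(1+\int|f|\log^+|f|\,d\mu)$.
\end{proposition}

\begin{proof}
Let $f\ge0$ and fix $n$. Give $B_n$ the uniform probability. The function $\Phi(t,\omega)=f(t^{-1}\omega)$ on $B_n\times\Omega$ has the same distribution as $f$. Let $\Phi^*(t,\omega)$ be the supremum over $i$ of the mean of $\Phi(\cdot,\omega)$ on $P\cap B_n$, where $P$ is the class of $t$ in $\cD_i$. By Doob's inequalities, $\Phi^*$ satisfies both stated bounds. So does
\[ f^*(\omega)=\frac1{\#B_n}\sum_{t\in B_n}\Phi^*(t,t\omega). \]

Let $m\le n-4\ell$. Lemma~\ref{antichain} gives at least $c\lambda^{n-m}$ elements $z\in B_{n-m-\ell}$ with disjoint cylinder sets. At least half of them satisfy $\#(\cC_z\cap B_n)\le C\lambda^m$. Summing over these $z$,
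\[ f^*(\omega)\ge c\lambda^{-n-m}\sum_z\ \sum_{t,t'\in\cC_z\cap B_n}f(t'^{-1}t\omega). \]
Any $g\in B_{2m}$ equals $b^{-1}b'$ with $b,b'\in B_m$. If $u$ connects $z$ to both $b$ and $b'$, then $t=zub$ and $t'=zub'$ contribute the term $f(g^{-1}\omega)$. Hence
\[ f^*\ge c\lambda^{-2m}\sum_{g\in B_{2m}}\pi(g)f\qquad\text{for all }m\le n-4\ell . \]
Take the supremum over these $m$ and let $n\to\infty$. Odd radii cost a factor $\lambda$.
\end{proof}

\section{Linear progress of typical elements}\label{progress}

\begin{lemma}\label{generic}
There are $\alpha>0$ and $0<\eta<1$ such that, for all $x\in G$ and $n,r\ge0$:
\begin{enumerate}
\item[(a)] $\#\{b\in B_n:x\wedge b\ge r\}\le Ce^{-\alpha r}\lambda^n$;
\item[(b)] $\#\{g\in S_n:\rho(g)\le2\eta n\}\le Ce^{-\alpha n}\lambda^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we may assume that $r$ is large and $r\le\min(n,\rho(x))$. Let $j=\lfloor r/10\rfloor$, and let $y_1,y_2$ be the vertices of a geodesic $[1,x]$ with $\rho(y_1)=3j$ and $\rho(y_2)=6j$. Write an element of the set as $b=b_1b_2$, with $b_1\in B_j$ and $b_2\in B_{n-j}$.

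For $y=y_i$ we have $y\wedge b=\rho(y)$, so $y^{-1}\wedge y^{-1}b\le2\delta$ by \eqref{gromov}. Also $y^{-1}\wedge y^{-1}b_1\ge2j>2\delta$. Therefore $y^{-1}b_1\wedge y^{-1}b\le2\delta$, which means that every path from $b_1$ to $b$ passes within $2\delta$ of $y$. So, once $b_2$ and a geodesic $[1,b_2]$ are fixed, each of $b_1^{-1}y_1$ and $b_1^{-1}y_2$ lies within $2\delta$ of one of its first $8j$ vertices. By \eqref{acyl} there are at most $(8j)^2K(2\delta)$ choices of $b_1$. The set thus has at most $Cj^2\lambda^{n-j}$ elements, which proves (a).

For (b), we first show that for each $r$
\begin{equation}\label{escape}
\sum_{\rho(a)\le r}\lambda^{-|a|}<\infty .
\end{equation}
To each $a\in B_n$ with $\rho(a)\le r$ and each $b\in B_{n-|a|}$, assign $aub\in B_{n+\ell}$, where $u$ connects $a$ to $b$. By Lemma~\ref{markers}(a) this map is at most $4K_{\kappa_0}(r+1)$-to-one. Lemma~\ref{growth} now bounds the partial sums of \eqref{escape}.

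Let $s=\alpha/8$, with $\alpha$ from (a). By \eqref{product} and the Cauchy-Schwarz inequality, for any $a$,
\[ \Big(\lambda^{-j}\sum_{b\in S_j}e^{-s(\rho(ab)-\rho(a))}\Big)^2\le\Big(\lambda^{-j}\sum_{b\in S_j}e^{-2s\rho(b)}\Big)\Big(\lambda^{-j}\sum_{b\in S_j}e^{4s(a^{-1}\wedge b)}\Big). \]
The last factor is uniformly bounded by (a). The other one tends to $0$ as $j\to\infty$, by \eqref{escape}. Fix $j$ such that the product is at most $1/4$ for all $a$. Since $S_{n+j}\subset S_nS_j$, induction gives $\sum_{g\in S_n}e^{-s\rho(g)}\le C2^{-n/j}\lambda^n$. Markov's inequality gives (b) for small $\eta$, after decreasing $\alpha$.
\end{proof}

\section{Cuts and bottlenecks}\label{cuts}

Order $\cX$, and order words first by length and then lexicographically. The \emph{normal form} of an element is the least word representing it. The set $\cL$ of normal forms is closed under taking subwords, and we identify it with $G$. For any word $w$, we write $|w|$ for its number of letters and $w[i]$ for its prefix of length $i$. Inside $\rho$, $d$ and $\wedge$, a word stands for the element it represents. A set of words is \emph{thin} if $\sum t^{|w|}$, taken over the set, converges for some $t>1/\lambda$.

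Let $k$ be a large integer, to be fixed in Lemma~\ref{cutfree}, and put $L=\eta k$.

\begin{definition}
A word $b$ is straight if $|b|\ge k$ and, for all integers $1\le j\le|b|/k$,
\[ \rho(b[jk])\ge(j+1)L\qquad\text{and}\qquad b[jk]\wedge b[k]\ge L . \]
We write $a\bowtie b$ if $k$ divides $|a|$, the words $a^{-1}$ and $b$ are straight, and $a^{-1}[k]\wedge b[k]\le L/2$. A cut of a word $w$ is a factorization $w=ab$ with $a\bowtie b$.
\end{definition}

If $a\bowtie b$, then
\begin{equation}\label{cutproduct}
a^{-1}[ik]\wedge b[jk]\le L/2\qquad(1\le i\le|a|/k,\ \ 1\le j\le|b|/k).
\end{equation}

\begin{lemma}\label{local}
The relation $\bowtie$ has the following properties.
\begin{enumerate}
\item[(a)] If $a\bowtie b$, then $a'\bowtie b'$ for each suffix $a'$ of $a$ whose length is a positive multiple of $k$, and each prefix $b'$ of $b$ with $|b'|\ge k$.
\item[(b)] If $a\bowtie u$ and $u\bowtie b$, then $a\bowtie ub$ and $au\bowtie b$.
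\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), let $|u|=ik$. By \eqref{product} and \eqref{cutproduct},
\[ \rho(u\,b[jk])\ge(i+1)L+(j+1)L-L,\qquad u\wedge u\,b[jk]\ge2L-L/2 . \]
Since $u\wedge u[k]\ge L$, the word $ub$ is straight. By symmetry so is $(au)^{-1}$. The other conditions are unchanged.
\end{proof}

\begin{lemma}\label{cutfree}
If $k$ is large, the normal forms without cuts form a thin set.
\end{lemma}

\begin{proof}
Call $w\in\cL$ \emph{bad} in either of two cases: $|w|\ge k$ and $\rho(w)\le2\eta|w|$; or $w=w_1w_2$ with $|w_1|=|w_2|=k$ and $w_1^{-1}\wedge w_2>L/2$. By Lemmas~\ref{growth} and~\ref{generic} there are at most $Ce^{-\beta m}\lambda^m$ bad words of length $m$, where $C$ and $\beta>0$ do not depend on $k$.

If $b\in\cL$ has $|b|\ge k$ and no bad prefix, then $\rho(b[i])>2\eta i$ for all $i\ge k$, so $b$ is straight. The same applies to $a^{-1}$ if $a$ has no bad suffix. So, if $w\in\cL$ has length $n\ge2k$ and no cut, each multiple of $k$ in $[k,n-k]$ lies in a closed interval that carries a bad subword. By Vitali's lemma there are disjoint such intervals whose triples cover these points. Each has length at least $k$, so their sevenfold enlargements cover $[0,n]$. Thus
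\[ w=g_0b_1g_1\cdots b_sg_s,\qquad g_i\in\cL,\quad b_i\text{ bad},\quad\textstyle\sum|b_i|\ge n/7 . \]

Give each $g_i$ the weight $(e^{-\beta/28}/\lambda)^{|g_i|}$ and each $b_i$ the weight $(e^{\beta/2}/\lambda)^{|b_i|}$. The product of the weights is at least $(e^{\beta/28}/\lambda)^n$. The total weight $W_1$ of all possible $g_i$ is finite and independent of $k$. The total weight $W_2$ of all bad words is at most $C\sum_{m\ge k}e^{-\beta m/2}$. For large $k$ we have $W_1W_2<1$, so $\sum_sW_1^{s+1}W_2^s<\infty$.
\end{proof}

From now on $k$ is fixed. The next two lemmas take the place of planarity.

\begin{lemma}\label{meeting}
There is $R_0$ with the following property. Let $n=\rho(x,y)\ge R_0$, and let $\gamma,\gamma'$ be word paths from $x$ to $y$ of length at most $2n/\eta$. Then there are vertices $z\in\gamma$ and $z'\in\gamma'$ with $d(z,z')\le R_0$ and $\rho(z',\{x,y\})\ge n/5$.
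\end{lemma}

\begin{proof}
Fix an integer $D>2\Delta+D(2\Delta)$. For large $n$, the middle half of a geodesic $[x,y]$ in $Y$ contains vertices $p_0,\dots,p_m$ spaced $D$ apart, with $m\ge n/(3D)$. There are vertices $z_0,\dots,z_m$, in this order along $\gamma$, with $\rho(z_i,p_i)\le\Delta$. To find $z_{i+1}$, apply the bottleneck property to $[p_i,z_i]$ followed by the rest of $\gamma$, and use $D>2\Delta$. Choose $z_i'$ on $\gamma'$ in the same way.

At most $m/3$ indices satisfy $d(z_i,z_{i+1})>18D/\eta$, and likewise for $\gamma'$. So for some $i$ both $u=z_i^{-1}z_{i+1}$ and $u'=z_i'^{-1}z'_{i+1}$ have word length at most $18D/\eta$. The element $g=z_i^{-1}z_i'$ satisfies $\rho(g,1)\le2\Delta$ and $\rho(gu',u)\le2\Delta$, while $\rho(u')\ge D(2\Delta)$. There are finitely many pairs $(u,u')$, so by \eqref{acyl} $g$ lies in a fixed finite set. Take $z=z_i$ and $z'=z_i'$.
\end{proof}

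\begin{lemma}\label{bottleneck}
For each $\kappa$ there is $R$ such that, if $a,b$ are straight words with $a\wedge b\le\kappa$, every word geodesic from $a$ to $b$ meets $B_R$.
\end{lemma}

\begin{proof}
Straightness gives $\rho(a[i])\ge\eta i-k$ for all $i$, and hence $a[i]\wedge a\ge\eta i-k$. The same holds for $b$. So for $i,j>(\kappa+k)/\eta$ we have $a[i]\wedge b[j]\le\kappa$, and
\begin{equation}\label{far}
\rho(a[i],b[j])\ge\eta(i+j)-2k-2\kappa .
\end{equation}

Suppose that a word geodesic from $a$ to $b$ avoids $B_R$. Let $U_a,U_b$ be the closed $R_0$-neighborhoods, for $d$, of the paths $\{a[i]\}$ and $\{b[j]\}$. Let $y$ be the first vertex of the geodesic in $U_b$, and let $x$ be its last vertex in $U_a$ that is not after $y$. The segment $\gamma'$ from $x$ to $y$ has no interior vertex in $U_a\cup U_b$.

Choose $i,j$ with $d(x,a[i])\le R_0$ and $d(y,b[j])\le R_0$. Then $i,j\ge R-R_0$. Let $\gamma$ run from $x$ to $a[i]$, back along $a$ to $1$, along $b$ to $b[j]$, and on to $y$. Its length is at most $i+j+2R_0$, and $\gamma'$ is no longer. If $R$ is large, \eqref{far} shows that Lemma~\ref{meeting} applies and that $\rho(x,y)>10R_0$. The resulting $z'$ is more than $2R_0$ from $x$ and $y$. So $z$ is not on the two short ends of $\gamma$, and $z'$ is an interior vertex of $\gamma'$ in $U_a\cup U_b$. This is a contradiction.
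\end{proof}

\section{A renewal structure for the spheres}\label{renewalsec}

For $a\in\cL$, let $\cF(a)=\{b:ab\in\cL,\ a\bowtie b\}$. The non-empty sets of this form are called \emph{states}.

\begin{lemma}\label{states}
The set $Q$ of states is finite.
\end{lemma}

\begin{proof}
If $a\bowtie b$, then $a^{-1}\wedge b\le L/2+k$ by \eqref{cutproduct}. Let $R$ be given by Lemma~\ref{bottleneck} for this bound. Then every word geodesic from $1$ to $ab$ meets $aB_R$.

When $\cF(a)\ne\emptyset$, define the \emph{type} of $a$ to consist of three items: the word $a^{-1}[k]$; the function $x\mapsto d(1,ax)-|a|$ on $B_{2R}$; and the set of $x\in B_{2R}$ for which the normal form of $ax$ precedes $a$. There are finitely many types. Let $a,a'$ have the same type and let $b\in\cF(a')$. Then $b\in\cL$ and $a\bowtie b$. It suffices to show that the normal form $w$ of the element $ab$ is the word $ab$.

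The path $w$ passes through $ax$ for some $x\in B_R$. If $|w|<|a|+|b|$, then
\[ d(1,a'b)\le d(1,a'x)+d(x,b)=|a'|-|a|+|w|<|a'|+|b|, \]
which is false. So $w=w_1w_2$ with $|w_1|=|a|$ and $|w_2|=|b|$. The path meets $aB_R$ at a time within $R$ of $|a|$, so $w_1$ is the normal form of $ax'$ for some $x'\in B_{2R}$.

Suppose that $w_1\ne a$. Then $w_1$ precedes $a$. So the normal form $w_1'$ of $a'x'$ has length $|a'|$ and precedes $a'$. The word $w_1'w_2$ then precedes $a'b$ and represents the same element, a contradiction. Hence $w_1=a$. Finally $w_2=b$, as both are normal forms of one element.
\end{proof}

\begin{proposition}\label{renewal}
There are a finite set $Q_0$ and a partition
\[ \cL=\cE\sqcup\bigsqcup_{q\in Q_0}\cA_q\cM_q\cT_q , \]
in which each word of $\cA_q\cM_q\cT_q$ factors uniquely, such that:
\begin{enumerate}
\item[(a)] $\cM_q\subset\cL$ is a free monoid, whose basis $\cP_q$ satisfies $\sum_{w\in\cP_q}\lambda^{-|w|}=1$;
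\item[(b)] the sets $\cE$, $\cA_q$, $\cT_q$ and $\cP_q$ are thin;
\item[(c)] $w\bowtie w'$ for all non-empty $w,w'\in\cM_q$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a state $q$ and $u\in q$, put $q\cdot u=\{b:ub\in q,\ u\bowtie b\}$. By Lemma~\ref{local}, $\cF(a)=q$ implies $\cF(au)=q\cdot u$. Form a graph on $Q$ with an edge from $q$ to $q\cdot u$, labelled $u$, for each cut-free $u\in q$ with $q\cdot u\ne\emptyset$.

We claim that the normal forms having a cut are exactly the products
\[ a\,u_1\cdots u_m\,b\qquad(m\ge0), \]
where $a\in\cL$ is cut-free, $u_1,\dots,u_m$ label a path from the state $\cF(a)$ to a state $q$, and $b\in q$ is cut-free; and that this expression is unique. Indeed, split a normal form at all its cuts. By Lemma~\ref{local} a cut of a piece would be a further cut of the whole word, so we get such a product. Conversely, in such a product $u_{i+1}\cdots u_mb\in\cF(au_1\cdots u_i)$ for all $i$, by descending induction. So the product lies in $\cL$ and all its junctions are cuts. By Lemma~\ref{local}(a) it has no other cut. This proves the claim. The same argument shows that the label of any path lies in $\cL$ and has its cuts exactly at the junctions. In particular, distinct paths from a state have distinct labels.

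Let $U(t)$ be the $Q\times Q$ matrix whose $(q,q')$ entry is $\sum t^{|u|}$, over the edges from $q$ to $q'$. By Lemma~\ref{cutfree} it is holomorphic on a disc of radius larger than $1/\lambda$. Paths inside a subset $Q'\subset Q$ are counted by $(\Id-U(t)|_{Q'})^{-1}$, which is meromorphic on that disc. The series counting each of the sets defined below is therefore meromorphic there too. If such a series converges at $1/\lambda$, it has no pole at that point. By Pringsheim's theorem it then converges beyond $1/\lambda$, and the set is thin.

Let $\cM_q$ be the set of labels of closed paths at $q$, including the empty word. It is freely generated by the set $\cP_q$ of first returns, and (c) holds. The counting series satisfy $M_q(t)=1/(1-P_q(t))<\infty$ for $0<t<1/\lambda$. Call $q$ \emph{recurrent} if $M_q(1/\lambda)=\infty$. In that case $P_q(1/\lambda)=1$, so $\cP_q$ is thin. Let $p_q$ be the greatest common divisor of the lengths in $\cP_q$. The renewal theorem \cite{Fe} gives $c_q>0$ with
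\begin{equation}\label{renewaltheorem}
\lambda^{-n}\#(\cM_q\cap S_n)\to c_q\qquad(n\to\infty,\ n\in p_q\mathbb N).
\end{equation}

Let $\cE$ consist of the cut-free normal forms and those whose path visits no recurrent state. Every path is made of at most $\#Q$ closed paths joined by single edges. So $\sum_{w\in\cE}\lambda^{-|w|}<\infty$, and $\cE$ is thin.

For any other normal form, let $q$ be the first recurrent state visited, and split the word at the first and last visits to $q$. The three factors can be chosen independently. This defines $Q_0$, $\cA_q$ and $\cT_q$. Since $\#B_n\le C\lambda^n$, \eqref{renewaltheorem} forces $\sum_{a\in\cA_q,\,b\in\cT_q}\lambda^{-|a|-|b|}<\infty$. So $\cA_q$ and $\cT_q$ are thin.
\end{proof}

\begin{remark}
The series $\sum_mU(t)^m$ converges for $0<t<1/\lambda$, and $\sum\sigma_nt^n$ diverges at $1/\lambda$. Hence $1/\lambda$ is the least positive zero of $\det(\Id-U(t))$. This function plays the part of the kneading determinant of \cite{AJLM}.
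\end{remark}

For $q\in Q_0$, let $\nu(w)=\lambda^{-|w|}$ on $\cP_q$, and let $W_j$ be the product of $j$ independent steps with law $\nu$. This walk visits $w\in\cM_q$ with probability $\lambda^{-|w|}$. Put
\[ \nu_n=\nu_n^q=\lambda^{-n}\sum_{w\in\cM_q\cap S_n}\delta_w , \]
a measure of mass $\|\nu_n\|\le1$, and put $\nu_n=0$ for $n<0$. For any representation $\pi$,
\begin{equation}\label{sphere}
\lambda^{-n}\sum_{g\in S_n\setminus\cE}\pi(g)=\sum_{q\in Q_0}\ \sum_{a\in\cA_q,\,b\in\cT_q}\lambda^{-|a|-|b|}\,\pi(a)\,\pi(\nu^q_{n-|a|-|b|})\,\pi(b).
\end{equation}

\section{The subgroups generated by the loops}\label{loops}

\begin{proposition}\label{index}
For each $q\in Q_0$, the subgroup $H_q$ generated by $\cM_q$ has finite index in $G$.
\end{proposition}

\begin{proof}
We omit the subscript $q$. The plan is to show that a typical element of $G$ has a definite proportion of its markers in every translate of $F^{-1}H$.

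Let $\kappa=L/2$. Non-empty words of $\cM$ are straight, so we can fix $w_0\in\cM$ with $\rho(w_0)\ge D_\kappa$. For $E\subset G$, let $n_T(g,E)$ be the number of $(w_0,\kappa)$-markers $a\in E$ of $g$ with $\rho(a)\le T$. By \eqref{cutproduct}, $a$ is such a marker of $aw_0b$ for all non-empty $a,b\in\cM$.

By the law of large numbers there are $c_0>0$, $T_0$ and an event of probability at least $1/2$ on which the following holds. For every $T\ge T_0$, there are at least $c_0T$ indices $j\ge1$ such that $|W_j|\le T$ and the next steps of the walk spell $w_0$. Define the decreasing sets
\[ G_T=\{g:n_{T'}(g,H)\ge c_0T'\text{ for all }T_0\le T'\le T\}, \]
and put
\[ Z_T=\{g:n_{2T}(g,F^{-1}H)<c_0T/2\}. \]
Let $\mathfrak m(E)$ be a fixed Banach limit of $\lambda^{-n}\#(E\cap B_n)$. This set function is finitely additive, $1\le\mathfrak m(G)<\infty$, and $\mathfrak m(hE)\le\lambda^{|h|}\mathfrak m(E)$.

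We claim that $\mathfrak m(Z_T)\to0$. Given $\varepsilon>0$, choose $T_1\ge T_0$ with $\mathfrak m(G_{T_1}\setminus G_T)<\varepsilon$ for all $T\ge T_1$. Call $w\in\cM$ \emph{good} if $\cC_w\subset G_{T_1}$. We have $\rho(W_j)\ge jL$. So by Lemma~\ref{markers}(b) there is $j_0$ such that, on the above event, $W_j$ is good for all $j>j_0$. Taking expectations,
\[ \sum_{w\text{ good},\ \rho(w)\le T}\lambda^{-|w|}\ge\tfrac12(c_0T-j_0)\qquad(T\ge T_0). \]
Hence there are $r$ and a finite set $V$ of good words, all with $\rho(w)=r$, such that $\sum_{w\in V}\lambda^{-|w|}\ge c_0/4$.

For $w\in V$ and $g\in Z_T$, let $u\in F$ connect $w$ to $g$. Then $wug\in\cC_w\subset G_{T_1}$. Suppose that $wug\in G_T$, so that it has at least $c_0T$ markers $a\in H$ with $\rho(a)\le T$. By Lemma~\ref{markers}(a) and (c), all but $K_\kappa(r+\ell+\kappa+1)$ of them give markers $(wu)^{-1}a\in F^{-1}H$ of $g$. For large $T$ this contradicts $g\in Z_T$. So, for large $T$, the map $(w,g)\mapsto wug$ sends $V\times Z_T$ into $G_{T_1}\setminus G_T$. As $\rho$ is constant on $V$, it is at most $4K_{\kappa_0}$-to-one. Counting in balls gives
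\[ \tfrac14c_0\lambda^{-\ell}\,\mathfrak m(Z_T)\le4K_{\kappa_0}\varepsilon , \]
and the claim follows.

Now let $h_1F^{-1}H,\dots,h_sF^{-1}H$ be pairwise disjoint. For large $T$ the claim provides $g\notin\bigcup_ih_iZ_T$. By Lemma~\ref{markers}(a) and (c), $n_{3T}(g,h_iF^{-1}H)\ge c_0T/3$ for each $i$. But $n_{3T}(g,G)\le K_\kappa(3T+1)$, so $s\le9K_\kappa/c_0$. For a maximal such family, $G=\bigcup_ih_iF^{-1}HF$. Thus finitely many cosets of conjugates of $H$ cover $G$. By Neumann's lemma \cite{Neu}, one of these conjugates has finite index, and hence so does $H$.
\end{proof}

The next lemma compares loops of equal length. It is what allows us to do without a reversible coding.

\begin{lemma}\label{weakmixing}
Let $q\in Q_0$, let $\pi$ be a unitary representation of $G$ and let $x$ be a unit vector. Suppose that, for every large $n\in p_q\mathbb N$, some subset $V_n$ of $\cM_q\cap S_n$ with at least half of its elements satisfies
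\[ \|\pi(w)x-\pi(w')x\|\le1\qquad(w,w'\in V_n). \]
Then $\pi$ has a non-zero finite-dimensional subrepresentation.
\end{lemma}

\begin{proof}
By \eqref{renewaltheorem}, $\#V_n\ge c\lambda^n$. By Lemma~\ref{generic}(a) there is $\kappa$, independent of $n$, such that at least half of the pairs in $V_n\times V_n$ satisfy $w\wedge w'\le\kappa$. For such a pair put $g=w^{-1}w'$. By Lemma~\ref{bottleneck}, $w^{-1}$ is within word distance $R$ of a vertex of the normal form of $g$, and this vertex has length between $n-R$ and $n+R$. So each $g$ comes from boundedly many such pairs, and $\#(V_n^{-1}V_n)\ge c\lambda^{2n}$.

The function $\psi(g)=|\langle\pi(g)x,x\rangle|^2$ is at least $1/4$ on $V_n^{-1}V_n\subset B_{2n}$. Thus $\sum_{g\in B_m}\psi(g)\ge c\lambda^m$ for all large $m$. Multiplying by $(s/\lambda)^m$ and summing over $m$, we get
\begin{equation}\label{abel}
\liminf_{s\uparrow1}\ (1-s)\sum_{g\in G}(s/\lambda)^{|g|}\psi(g)>0 .
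\end{equation}

Now $\psi$ is a coefficient of $\Pi=\pi\otimes\bar\pi$. Suppose that $\Pi$ has no non-zero vector with a finite orbit. For $q'\in Q_0$ and a vector $y$, the vectors $y_s=(1-s)\sum_ns^n\Pi(\nu^{q'}_n)y$ have norm at most $\|y\|$ and satisfy
\[ y_s=(1-s)y+\sum_{w\in\cP_{q'}}(s/\lambda)^{|w|}\Pi(w)y_s . \]
Any weak limit point $y'$ as $s\uparrow1$ therefore equals $\sum_{w\in\cP_{q'}}\lambda^{-|w|}\Pi(w)y'$. By strict convexity $y'$ is fixed by $H_{q'}$, so $y'=0$ by Proposition~\ref{index}. By \eqref{sphere} and dominated convergence, the expression in \eqref{abel} tends to $0$, a contradiction.

So some non-zero Hilbert-Schmidt operator $T$ has finitely many conjugates under $\pi(G)$. The sum of the conjugates of $T^*T$ is positive, compact, non-zero and commutes with $\pi$. The eigenspace of any positive eigenvalue is the required subrepresentation.
\end{proof}

Let $H_q'$ be the subgroup generated by the elements $w^{-1}w'$ with $w,w'\in\cM_q$ and $|w|=|w'|$. Lemma~\ref{weakmixing} applies to $\ell^2(G/H_q')$ and the indicator of the trivial coset. The orthogonal projection onto the resulting subspace has constant diagonal and finite non-zero trace, so $H_q'$ has finite index. We define
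\[ N=\bigcap_{q\in Q_0}\ \bigcap_{g\in G}gH_q'g^{-1}. \]
This is a normal subgroup of finite index, and it is contained in $G^+$.

\section{Proof of Theorem~\ref{A}}\label{proofA}

Fix $q\in Q_0$. Given $n>m$, let $W$ be the first position of the walk with $|W|\ge n-m$, and let $O=|W|-(n-m)$ be the overshoot. For a vector $x$ in a representation $\pi$, put $x_n=\pi(\nu_n)x$. The strong Markov property gives
\begin{equation}\label{stop}
x_n=\mathbb E\big[\pi(W)\,x_{m-O}\big].
\end{equation}
The law of $W$ restricted to the event $O=i$ is at most $\nu_{n-m+i}$, with equality for $i=0$. Summing over the position before $W$, we also get
\begin{equation}\label{overshoot}
\mathbb P(O>J)\le\varepsilon_J:=\sum_{j>J}\nu\{w:|w|>j\},
\end{equation}
and $\varepsilon_J\to0$ because $\cP_q$ is thin.

\begin{lemma}\label{mean}
If a unitary representation $\pi$ has no non-zero $N$-invariant vector, then $\|\pi(\nu_n)x\|\to0$ for every $x$.
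\end{lemma}

\begin{proof}
The operators $\pi(\nu_n)$ are contractions. Splitting $\pi$, we may assume that it is either finite-dimensional or has no non-zero finite-dimensional subrepresentation. The indices $j,m,n$ below run through multiples of $p_q$, since $\nu_n=0$ otherwise. Suppose that the lemma fails, and scale $x$ so that $\limsup\|x_n\|=1$.

In \eqref{stop}, separate the events $O=0$, $0<O\le m/2$ and $O>m/2$. This gives
\begin{equation}\label{sharp}
\|x_n\|\le\|\pi(\nu_{n-m})x_m\|+1-\|\nu_{n-m}\|+o(1)
\end{equation}
as $m\to\infty$, uniformly in $n>m$. Taking the upper limit in $n$ and using \eqref{renewaltheorem}, we find $c_q\le c_q\|x_m\|+o(1)$. So $\|x_m\|\to1$. Returning to \eqref{sharp}, the unit vectors $y_m=x_m/\|x_m\|$ satisfy
\[ \sup_j\big(\|\nu_j\|-\|\pi(\nu_j)y_m\|\big)\to0 . \]

If $\pi$ is finite-dimensional, a limit point $y$ of $(y_m)$ has $\|\pi(\nu_j)y\|=\|\nu_j\|$ for all $j$. So $\pi(w)y$ depends only on the length of $w\in\cM_q$. Then $y$ is fixed by $H_q'\supset N$, a contradiction.

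In the other case, fix a large $m$. For all large $j$, the mean of the unit vectors $\pi(w)y_m$, $w\in\cM_q\cap S_j$, has norm at least $0.99$. By Chebyshev's inequality at least half of them lie within $1/2$ of this mean. This contradicts Lemma~\ref{weakmixing}.
\end{proof}

\begin{lemma}\label{finite}
Let $\phi$ be a homomorphism from $\cM_q$ to a finite group. Then $\phi_*\nu_n$ converges along the residue classes of some modulus. Its Ces\`aro means converge to a positive multiple of the counting measure on $\phi(\cM_q)$.
\end{lemma}

\begin{proof}
The image $\phi(\cM_q)$ is a subgroup. Consider the Markov chain on the pairs $(\gamma,j)$ with $\gamma\in\phi(\cM_q)$ and $0\le j<\sup_{w\in\cP_q}|w|$. It moves from $(\gamma,j)$ to $(\gamma,j-1)$ if $j>0$, and from $(\gamma,0)$ to $(\gamma\phi(w),|w|-1)$ with $w$ distributed according to $\nu$. Then $\phi_*\nu_n(\gamma)$ is the probability of going from $(1,0)$ to $(\gamma,0)$ in $n$ steps. The chain is irreducible and has the finite stationary measure $(\gamma,j)\mapsto\nu\{w:|w|>j\}$. Both statements follow from the limit theorem for positive recurrent chains \cite{Fe}.
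\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Since $\sigma_n\ge\lambda^n$, we have $|A_nf|\le Mf$. So (a) follows from Proposition~\ref{maximal}.

For (b), first let $f$ be bounded with $E_Nf=0$. As $N$ is normal, the kernel of $E_N$ is $G$-invariant. By Lemma~\ref{mean}, $f_n=\pi(\nu_n)f$ tends to $0$ in $L^2$. By \eqref{stop} and \eqref{overshoot}, for $n>m\ge J$,
\[ |f_n|\le\sum_{i=0}^JM(f_{m-i})+\varepsilon_J\|f\|_\infty . \]
The right side does not depend on $n$. By Proposition~\ref{maximal},
\[ \big\|\limsup_n|f_n|\big\|_2\le C\sum_{i=0}^J\|f_{m-i}\|_2+\varepsilon_J\|f\|_\infty . \]
Letting $m\to\infty$ and then $J\to\infty$, we see that $f_n\to0$ almost everywhere. This applies to every $q\in Q_0$ and every translate $\pi(b)f$. The weights in \eqref{sphere} are summable and $\cE$ is thin. So $A_nf\to0$ almost everywhere.

Next, by Lemma~\ref{finite} and \eqref{sphere}, there is $p$ such that $\lambda^{-n}\#(S_n\cap\gamma)$ converges along each class $n\equiv r\pmod p$, for every $\gamma\in G/N$. For each $r$ these limits have sum at least $1$. Normalizing them defines $\tau_r$, and gives (b) for $N$-invariant functions. Writing $f=E_Nf+(f-E_Nf)$, we obtain (b) for bounded $f$.

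Let $f\in L\log L$ and let $f^{(j)}$ be its truncations. Proposition~\ref{maximal}, applied to $t(f-f^{(j)})$, gives $\limsup_j\|M(f-f^{(j)})\|_1\le C/t$ for every $t>0$. So the convergence passes from $f^{(j)}$ to $f$. If $N$ is ergodic, all $p$ limits equal $\int f\,d\mu$. The ball averages, being weighted means of the $A_nf$, then have this limit too.

For (c), let $\pi$ be the representation on functions of mean zero. The operator $\Lambda(z)=\sum_{w\in\cP_q}(z/\lambda)^{|w|}\pi(w)$ is holomorphic on a disc of radius larger than $1$, and
\[ \sum_nz^n\pi(\nu_n)=(\Id-\Lambda(z))^{-1}\qquad(|z|<1). \]
Suppose that $\Id-\Lambda(z)$ is not invertible for some $|z|=1$. As $\|\Lambda(z)\|\le1$, the number $1$ is on the boundary of the spectrum. So there are unit vectors $x_i$ with $\Lambda(z)x_i-x_i\to0$. Then $z^{|w|}\pi(w)x_i-x_i\to0$ for each $w\in\cP_q$, and hence for each $w\in\cM_q$. Thus the $x_i$ are almost invariant under $H_q'\supset N$, contrary to the hypothesis. So the inverse is holomorphic on a larger disc, and $\|\pi(\nu_n)\|$ decays exponentially. Now \eqref{sphere} and Proposition~\ref{renewal}(b) give (c).
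\end{proof}

\section{Geometric presentations and examples}\label{geometric}

\subsection{Wide words}
Assume the hypotheses of Theorem~\ref{B}, and let $\chi$ be the Euler characteristic. Make each face of the Cayley 2-complex a regular Euclidean polygon of side $1$. The link of a vertex is then a circle of length $2\pi(1-\chi)\ge4\pi$, so the complex is CAT(0) \cite{BH}. The elements of $\cX$ are points of this circle, and adjacent ones are less than $\pi$ apart.

Call a word \emph{wide} if, for any consecutive letters $x,y$, the distance from $x^{-1}$ to $y$ in the link exceeds $\pi$. A wide path is a CAT(0) geodesic, and is therefore the only word geodesic between its ends. In particular wide words lie in $\cL$. If $y,y'$ are equal or adjacent generators, the points at distance more than $\pi$ from both contain an arc longer than $\pi$. Hence
\begin{equation}\label{wide}
\text{there is $x\in\cX$ such that $xy$ and $xy'$ are both wide.}
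\end{equation}
Inverses of wide words are wide, so wide words can be extended in both directions.

\begin{lemma}\label{attract}
For each $D$ there is $n_0$ such that, if the ends of a word geodesic are within $D$ of those of a wide path of length $n\ge n_0$, the two paths share a vertex.
\end{lemma}

\begin{proof}
Suppose that the word geodesic $\gamma$ is disjoint from the wide path, and project it to that path by nearest points. The projection is $1$-Lipschitz and crosses at least $n-2D-2$ interior vertices. For each such vertex $v$ there is a subpath $\gamma_v$ projecting to $v$, whose ends are limits of points projecting before and after $v$ respectively.

Seen from $v$, the subpath $\gamma_v$ starts within angle $\pi/2$ of the incoming edge and ends within angle $\pi/2$ of the outgoing edge. By wideness it sweeps an angle bounded below. It also avoids a ball of fixed radius about $v$, and the projection onto this ball is $1$-Lipschitz. So $\gamma_v$ has length at least a constant $c>0$. Hence $\gamma$ has length at least $(1+c)(n-2D-2)$. For large $n$ this exceeds $n+2D$, which is impossible.
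\end{proof}

\begin{lemma}\label{synchronize}
There is $n_1$ such that every wide word $z$ with $|z|\ge n_1$ satisfies:
\begin{enumerate}
\item[(a)] if $az\in\cL$ and $zb\in\cL$, then $azb\in\cL$;
\item[(b)] the normal forms that do not contain $z$ form a thin set.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $azb$ is an $n_1$-local geodesic in a hyperbolic graph. For large $n_1$ it stays within a uniform distance of the normal form $w$ of $azb$ \cite[III.H.1.13]{BH}. By Lemma~\ref{attract}, $w$ passes through a vertex $az'$, where $z=z'z''$. Its two parts are the normal forms of $az'$ and $z''b$, so $w=azb$.

For (b) we use a theorem of Arzhantseva and Lysenok \cite{AL}. In a non-elementary hyperbolic group there is $C$ such that, for every $h$, the normal forms with no subword representing an element of $B_ChB_C$ have growth rate less than $\lambda$. Apply it to a wide word $h=z_1zz_2$ with $z_1,z_2$ long. By hyperbolicity and Lemma~\ref{attract}, a word geodesic whose ends are within $C$ of those of $h$ meets both $z_1$ and $z_2$. It meets them in this order if $n_1>2C$. Between the two meeting points it coincides with $h$, so it contains $z$.
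\end{proof}

\subsection{Identifying the limit}
\begin{proof}[Proof of Theorem~\ref{B}]
Fix a wide word $z$ of length $n_1$, and let
\[ \cM=\{w:wz\in\cL\text{ and }wz\text{ begins with }z\}. \]
Split each normal form containing $z$ just before its first and its last occurrence of $z$. By Lemma~\ref{synchronize}, $\cM$ is a free monoid with a thin basis $\cP$, and $\cL=\cE\sqcup\cA\cM\cT$ with $\cE,\cA,\cT$ thin. The growth series has radius of convergence $1/\lambda$, so $\sum_{w\in\cP}\lambda^{-|w|}=1$. Hence \eqref{sphere} and Lemma~\ref{finite} hold for this decomposition as well.

For a word $w$ put $\hat w=(w,|w|)\in G\times\mathbb Z$. Let $\hat G$ be generated by the $\hat x$ with $x\in\cX$, and let $\Gamma$ be generated by the $\hat w$ with $w\in\cM$. We claim that $\Gamma=\hat G$.

Let $y$ be wide of length $n_1$. By Lemma~\ref{synchronize}(b), applied to the three thirds of a long word, some normal form contains $z,y,z$ in this order. So there are $a,b$ such that $ay\in\cL$ begins with $z$ and $bz\in\cL$ begins with $y$. For any such $a$ we have $ab\in\cM$. Therefore the coset $\phi(y)=\Gamma\hat a$ does not depend on $a$. By Lemma~\ref{synchronize}(a),
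\[ \phi(y')=\phi(y)\hat u\qquad\text{whenever $|y'|=n_1$ and $uy'$ is wide and begins with $y$.} \]
Take $u=y$ and use \eqref{wide}. This shows that $\phi$ agrees on wide words whose first letters are equal or adjacent. So $\phi$ is constant, equal to $\phi(z)=\Gamma$. Taking for $u$ any single letter now proves the claim.

Choose $p$ even, such that Theorem~\ref{A} holds and the images of $\nu_n$ in $G/N$ converge along the classes modulo $p$. Let $K$ be the image of $\hat G$ in $G/N\times\mathbb Z/p$. By the claim $\cM$ maps onto $K$. By the Ces\`aro statement of Lemma~\ref{finite}, the limit of $\nu_n(\gamma)$ along $n\equiv r$ is a fixed positive multiple of $1_K(\gamma,r)$. The function $1_K$ is invariant under multiplication by $\hat G$ on both sides, so \eqref{sphere} gives
\[ \lambda^{-n}\#(S_n\cap\gamma)\to c\,1_K(\gamma,r)\qquad(n\equiv r\bmod p), \]
with $c>0$ independent of $\gamma$ and $r$.

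The fibres of $K$ over $\mathbb Z/p$ all have the same size, so $\sigma_n\lambda^{-n}$ converges. The group $\hat G$ consists of the pairs $(g,n)$ such that $g$ is represented by a word whose length has the parity of $n$. So $\tau_r$ is uniform on $G^+/N$ for even $r$. If some relation has odd length, $\tau_r$ is uniform on $G/N$ for all $r$. Theorem~\ref{A}(b) completes the proof.
\end{proof}

\subsection{Examples}
Let both basis elements of $F_2$ act on $\{1,-1\}$ by changing sign, and let $f(\omega)=\omega$. For the standard generators, $A_nf=(-1)^nf$. So the modulus $p$ is needed. Now let $\cX$ consist of all reduced words of length one or two. The new sphere of radius $n$ is the union of the old spheres of radii $2n-1$ and $2n$, whose sizes are in ratio $1:3$. Then $A_nf=f/2$ for $n\ge1$. So the limit in Theorem~\ref{A} need not be $G$-invariant.

Let $\Sigma$ be a closed orientable surface of genus at least two. Goldman \cite{Go} proved that its mapping class group acts ergodically, for the symplectic measure, on the moduli spaces of representations of $\pi_1(\Sigma)$ in $\mathrm{SU}(2)$ and in $\mathrm{SU}(2)\times\mathrm{SU}(2)$. The first action is therefore weakly mixing. By Theorem~\ref{A}(b), for every finite symmetric generating set, the images of almost every representation under the spheres $S_n$ become equidistributed.

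For $n\ge6$ the group $\mathrm{Out}(F_n)$ has property (T) \cite{KKN}, and so does its subgroup $N$. By Theorem~\ref{A}(c) and the Borel-Cantelli lemma, in each weakly mixing action and for each word metric, the spherical averages of an $L^2$ function converge to its mean exponentially fast at almost every point.

\begin{thebibliography}{AJLM}

\bibitem[AJLM]{AJLM} Ll. Alsed\`a, D. Juher, J. Los and F. Ma\~nosas, \emph{Entropy stability and Milnor-Thurston invariants for Bowen-Series-like maps}, arXiv preprint, 2023.

\bibitem[AL]{AL} G. Arzhantseva and I. Lysenok, \emph{Growth tightness for word hyperbolic groups}, Math. Z. 241 (2002).

\bibitem[Ba]{Ba} S. Balasubramanya, \emph{Acylindrical group actions on quasi-trees}, Algebr. Geom. Topol. 17 (2017).

\bibitem[BN]{BN} L. Bowen and A. Nevo, \emph{von Neumann and Birkhoff ergodic theorems for negatively curved groups}, arXiv:1303.4109.

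\bibitem[BS]{BS} R. Bowen and C. Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES 50 (1979).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bu]{Bu} A. Bufetov, \emph{Convergence of spherical averages for actions of free groups}, Ann. of Math. 155 (2002).

\bibitem[BKK]{BKK} A. Bufetov, M. Khristoforov and A. Klimenko, \emph{Ces\`aro convergence of spherical averages for measure-preserving actions of Markov semigroups and groups}, Int. Math. Res. Not. (2012).

\bibitem[BKS]{BKS} A. Bufetov, A. Klimenko and C. Series, \emph{Convergence of spherical averages for actions of Fuchsian groups}, arXiv:1805.11743.

\bibitem[CIV]{CIV} M. Campanino, D. Ioffe and Y. Velenik, \emph{Ornstein-Zernike theory for finite range Ising models above $T_c$}, Probab. Theory Related Fields 125 (2003).

\bibitem[Ca]{Ca} J. Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata 16 (1984).

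\bibitem[Ch]{Ch} I. Choi, \emph{Acylindrically hyperbolic groups and counting problems}, arXiv:2504.20985.

\bibitem[DY1]{DY1} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

\bibitem[DY2]{DY2} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem[Fe]{Fe} W. Feller, \emph{An introduction to probability theory and its applications}, Vol.~I, third edition, Wiley, 1968, Chapters XIII and XV.

\bibitem[FN]{FN} K. Fujiwara and A. Nevo, \emph{Maximal and pointwise ergodic theorems for word-hyperbolic groups}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[FS]{FS} K. Fujiwara and Z. Sela, \emph{The rates of growth in a hyperbolic group}, Invent. Math. 233 (2023).

\bibitem[GTT]{GTT} I. Gekhtman, S. Taylor and G. Tiozzo, \emph{Counting problems in graph products and relatively hyperbolic groups}, arXiv:1711.04177.

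\bibitem[Go]{Go} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997).

\bibitem[GMM]{GMM} S. Gou\"ezel, F. Math\'eus and F. Maucourant, \emph{Entropy and drift in word hyperbolic groups}, Invent. Math. 211 (2018).

\bibitem[KKN]{KKN} M. Kaluba, D. Kielak and P. Nowak, \emph{On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\mathbb Z)$}, Ann. of Math. 193 (2021).

\bibitem[Lo]{Lo} J. Los, \emph{Volume entropy for surface groups via Bowen-Series-like maps}, J. Topol. 7 (2014).

\bibitem[Ma]{Ma} J. Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. 9 (2005).

\bibitem[Neu]{Neu} B. H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. 29 (1954).

\bibitem[Nev]{Nev} A. Nevo, \emph{Pointwise ergodic theorems for actions of groups}, arXiv:math/0601222.

\bibitem[NS]{NS} A. Nevo and E. Stein, \emph{A generalization of Birkhoff's pointwise ergodic theorem}, Acta Math. 173 (1994).

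\bibitem[Os]{Os} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[PS]{PS} M. Pollicott and R. Sharp, \emph{Ergodic theorems for actions of hyperbolic groups}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem[Si]{Si} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).

\bibitem[Ta]{Ta} T. Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, arXiv:1505.04725.

\end{thebibliography}
\end{document}
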